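\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Hone}{{\rm H}^1}
\newcommand{\ab}{{\rm ab}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\claim}[1]{\par\vskip6pt\noindent{\it Claim #1.\/}\ }
\newcommand{\pfclaim}[1]{\par\vskip3pt\noindent{\it Proof of Claim #1\/}:\ }

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{A metabelian Hom-form of the Neukirch--Uchida theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $K$ and $L$ be number fields such that, for every prime $\ell$,
the field $K$ has no more independent $\Z_\ell$-extensions than $L$.
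We prove that every open homomorphism from the maximal metabelian
Galois group of $K$ to that of $L$ is induced on abelianizations by a
unique embedding $L\hookrightarrow K$. Compatibility with
decomposition groups or cyclotomic characters is not assumed. This
settles the metabelian form of Uchida's conjecture for endomorphisms
over all number fields, for real abelian $K$, and, under Leopoldt's
conjecture, for all totally real $K$.\footnote{{\it 2020 Mathematics
Subject Classification.} Primary 11R32; Secondary 11R34, 11R37.}
\end{abstract}

\section{Introduction}
\subsection{Uchida's conjecture}

By the theorem of J. Neukirch and K. Uchida \cite{N}, \cite{U1}, all
isomorphisms between absolute Galois groups of number fields come from
field isomorphisms. In 1981 Uchida \cite{U2} proposed that bijectivity
should play no role here. For absolute Galois groups, his conjecture
is the following assertion:
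\begin{quote}
{\small Every continuous homomorphism $G_K\to G_L$ with open image is
induced by a unique embedding $\overline L\hookrightarrow\overline K$
which maps $L$ into $K$.}
\end{quote}
He proved this for $K=\Q$. The difficulty in general is that a
homomorphism with a kernel is not known in advance to respect
decomposition groups, or the residue characteristics of those which
it does respect. Y. Hoshi \cite{H} reduced the conjecture to
compatibility with the cyclotomic characters. It has recently been
proved, for all solvably closed extensions, in \cite{OA}.

One can also ask how small a quotient of the Galois group suffices.
A number field is determined neither by the maximal abelian quotient
\cite{On} nor by the maximal two-step nilpotent one \cite{KP}.
M. Sa\"\i di and A. Tamagawa \cite{ST} showed that it is determined by
the maximal three-step solvable quotient, and asked whether two steps
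are enough. For open homomorphisms, conditional finite-step results
were obtained in \cite{CS} and \cite{MS}. Y. Mao \cite{M} removed the
cyclotomic hypothesis for homomorphisms given on the four-step
solvable quotients.

This note deals with open homomorphisms given only on the two-step
solvable quotients. In view of \cite{On}, the number of steps cannot
be lowered further.

\subsection{Statement of the Theorem}

For a number field $F$, let $F^{\ab}$ be its maximal abelian
extension, let $F^{(2)}:=(F^{\ab})^{\ab}$, and set
$$
A_F:=\Gal(F^{\ab}|F),\qquad \Gamma_F:=\Gal(F^{(2)}|F).
$$
Homomorphisms of profinite groups are understood to be continuous, and
are called open if their image is open. A homomorphism
$\varphi:\Gamma_K\to\Gamma_L$ induces $\varphi^{\ab}:A_K\to A_L$.
A field embedding $\tau:L\hookrightarrow K$ also defines a map
$$
\theta_\tau:A_K\to A_L,\qquad
g\mapsto\tilde\tau^{-1}\circ g\circ\tilde\tau,
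$$
which does not depend on the choice of a prolongation
$\tilde\tau:L^{\ab}\hookrightarrow K^{\ab}$.

Let $\rho_\ell(F):=\dim_{\Q_\ell}\Hom(A_F,\Q_\ell)$ be the number of
independent $\Z_\ell$-extensions of $F$, and $r_2(F)$ the number of its
complex places. By class field theory,
$$
r_2(F)+1\le\rho_\ell(F)\le[F:\Q].
$$
Leopoldt's conjecture for $F$ and $\ell$ says that the first
inequality is an equality. It is known for all $\ell$ if $F|\Q$ is
abelian \cite{B}. Density will mean Dirichlet density.

\begin{thm}\label{main}
Let $K$ and $L$ be number fields such that
$$
\rho_\ell(K)\le\rho_\ell(L)\quad
\hbox{for all primes $\ell$ outside a set of density zero.}
\leqno{\indent(*)}
$$
Then for every open homomorphism $\varphi:\Gamma_K\to\Gamma_L$ there is
a unique field embedding $\tau:L\hookrightarrow K$ such that
$\varphi^{\ab}=\theta_\tau$.
\end{thm}

\begin{cor}\label{cor}
{\rm 1)} Let $K$ be any number field. Every open endomorphism of
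$\Gamma_K$ is injective, and acts on $A_K$ as $\theta_\tau$ for a unique
automorphism $\tau$ of $K$. In particular, $\Gamma_K$ is Hopfian.

{\rm 2)} Let $K$ be a totally real field which satisfies Leopoldt's
conjecture for all $\ell$ outside a set of density zero, e.g., a real
abelian field. Then the conclusion of Theorem~\ref{main} holds for
every number field $L$.
\end{cor}

We make three comments. First, $(*)$ is a condition on the two fields,
and nothing but openness is required of $\varphi$. The condition holds
whenever $\Gamma_K\cong\Gamma_L$, so the isomorphisms in Question~1 of
\cite{ST} are included as a special case.

Second, we do not obtain the metabelian Hom-form for all pairs $K,L$.
Without $(*)$, for instance for $L=\Q$ and $K$ totally imaginary, we do
not know whether the conclusion holds. For a general totally real $K$
and arbitrary $L$, the result depends on Leopoldt's conjecture as
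stated.

Finally, some of the tools are familiar. Claims 1 and 3 below are
variants of Neukirch's method of Brauer groups \cite{N}, which was
adapted to finite-step quotients in \cite{ST}. For isomorphisms,
Claim~4 is contained in Proposition~4.9 of \cite{ST}, where it is proved
by Iwasawa theory. Pulling back Kummer classes along an open
homomorphism is a standard device when the cyclotomic characters are
known to match, see e.g.\ \cite{CP}. The main point here is a dimension
count for these pull-backs. The $\ell$-units belonging to a totally odd
character of $A_L$ which splits at $\ell$ are too numerous to be mapped
to units on the side of $K$. This forces a local correspondence at
places above $\ell$, and there the residue characteristic is preserved
by construction.

\section{Proof of Theorem \ref{main}}

We fix an open homomorphism $\varphi$ and put $\theta:=\varphi^{\ab}$,
$n:=[L:\Q]$ and $d:=[K:\Q]$. We also regard $\varphi$ and $\theta$ as
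maps on $G_K$. The groups $A_F$ are written additively, $B(\ell)$
denotes the pro-$\ell$ part of a profinite abelian group $B$, and
$I_\fp\subset D_\fp\subset A_F$ are the inertia and decomposition groups
of a place $\fp$ of $F$. We shall prove two assertions, of which only
the first uses $(*)$:
\begin{enumerate}
\item[i)] There is an integer $N\ge1$ such that, for all primes $\ell$
which split completely in $L$ and lie outside a set of density zero,
some place $\lambda|\ell$ of $K$ satisfies
$N\theta(D_\lambda)\subseteq\sum_{\fl|\ell}D_\fl$.
\item[ii)] If i) holds, then $\theta=\theta_\tau$ for a unique
embedding $\tau:L\hookrightarrow K$.
\end{enumerate}

We begin with four general facts. In them, $F$ is a number field,
$\ell$ is a prime, and $\chi_F:A_F\to\Z_\ell^\times$ is the $\ell$-adic
cyclotomic character.

\vskip5pt
a) The group $D_\fp$ is the profinite completion of $F_\fp^\times$, and
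for a finite set $S$ of places the map
$\bigoplus_{\fp\in S}D_\fp\to A_F$ is injective. If $S$ contains no
place above $2$, then $\bigoplus_{\fp\in S}D_\fp/m\to A_F/m$ is
injective for all $m\ge1$.
\vskip3pt

This is the dual form of the Grunwald--Wang theorem
(\cite{AT}, Ch.~X, Theorem~5). In particular, $D_\fp(\ell)$ has
$\Z_\ell$-rank at least $2$ if $\fp|\ell$. For every other finite place
it has rank $1$, and its torsion subgroup is $I_\fp(\ell)$.

\vskip5pt
b) Let $E|\Q$ be algebraic, possibly infinite, and let $E'|E$ be cyclic
of $\ell$-power degree. An element of $E^\times$ is a norm from $E'$ if
it is a local norm at every place of $E$. The local condition is empty
at finite places whose local degree over $\Q$ is divisible by
$\ell^\infty$.
\vskip3pt

Here localizations are unions of completions of number fields. The
cyclic algebra in question is defined over a number field
$E_0\subset E$. For the number fields between $E_0$ and $E$, the finite
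sets of places at which it does not split form an inverse system. If
the limit is empty, then so is one of the sets, and the Hasse principle
for Brauer groups applies. The last assertion holds because restriction
multiplies local invariants by the local degree.

\vskip5pt
c) Let $\nu:A_F\to\Qlb^\times$ have finite order, let $F_\nu|F$ be the
extension which it cuts out, and let $S$ be a finite set of finite
places containing those above $\ell$. Denote by
$$
U(F,\nu,S)\subseteq\Hone\big(G_F,\Qlb(\chi_F\nu)\big)
$$
the space of classes which are unramified, i.e., trivial on inertia, at
all finite places outside $S$. Then Kummer theory identifies
$U(F,\nu,S)$ with
$\big({\mathcal O}_{F_\nu,S}^\times\otimes\Qlb(\nu)\big)^{\Gal(F_\nu|F)}$.
For $\nu\ne1$ one has
$$
\dim U(F,\nu,S)=\#\{\,\fp \mid \fp\in S\hbox{ or }\fp|\infty,\
 \nu(D_\fp)=1\,\},
$$
and for $\nu=1$ the dimension is one less than this number.
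\vskip3pt

Cohomology is continuous, computed over a finite extension of $\Q_\ell$
and then extended to $\Qlb$. The identification follows by restriction
to $F_\nu$ from the Kummer sequence and the finiteness of the class
group. The dimension formula is Dirichlet's $S$-unit theorem with
Galois action.

\vskip5pt
d) For a continuous character $\psi$ of $A_L$ with values in a finite
extension of $\Q_\ell$, the map $\varphi$ induces an injection
$$
\varphi^*:\Hone\big(G_L,\Qlb(\psi)\big)\hookrightarrow
\Hone\big(G_K,\Qlb(\psi\circ\theta)\big).
$$

Indeed, a cocycle on $G_L$ restricts to a homomorphism on
$G_{L^{\ab}}$, and therefore factors through $\Gamma_L$. With these
coefficients, restriction to the open subgroup $\varphi(G_K)$ is
injective, and so is inflation from it to $G_K$.

\vskip5pt
We next study $\varphi$ at the places prime to $\ell$. Put
$$
\varepsilon_\ell:=(\chi_L\circ\theta)\cdot\chi_K^{-1}:
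G_K\to\Z_\ell^\times,
$$
and write $\theta^\ell:G_K\to A_L(\ell)$ for the $\ell$-component of
$\theta$. Let $v\nmid\ell$ be a finite place of $K$, with residue field
of order $q_v$. In $G_K$, choose a generator $t$ of an $\ell$-Sylow
subgroup of an inertia group at $v$, and a Frobenius lift $f$ with
$ftf^{-1}=t^{q_v}$. The $\Z_\ell$-module
$$
B_v:=\theta^\ell(D_v)
$$
is generated by $\theta^\ell(f)$ and the torsion element $\theta(t)$.
So its infinite closed subgroups are open. By a), there is therefore at
most one place $\fp$ of $L$ for which $B_v\cap D_\fp$ is infinite. If
it exists, we denote it by $\fp(v)$.

The element $s:=t^{q_v-1}$ is a commutator, so $\varphi(s)$ fixes
$L^{\ab}$. Its action on $\ell$-power roots defines a homomorphism
$$
w_v:(L^{\ab})^\times\to\Z_\ell(1),\qquad
a\mapsto\big(\varphi(s)(a^{1/\ell^j})/a^{1/\ell^j}\big)_j .
$$
We call $v$ {\it active\/} (for $\ell$) if $w_v\ne0$. From
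$fsf^{-1}=s^{q_v}$ and the equivariance of the Kummer pairing we get
$q_v\,w_v(\theta(f)a)=\chi_L(\theta(f))\,w_v(a)$, that is,
$$
w_v\big(\theta(f)a\big)=\varepsilon_\ell(f)\,w_v(a).
\leqno{\indent(\dag)}
$$

\claim{1} Let $v$ be active. Then $\varepsilon_\ell(D_v)$ is finite,
the place $\fp(v)$ exists and is prime to $\ell$, and $w_v(a)=0$
whenever $a$ is a unit at all places above $\fp(v)$.

\pfclaim{1} Every element of $L^{\ab}$ is fixed by a positive power of
$\theta(f)$. Since $w_v\ne0$, relation $(\dag)$ gives
$\varepsilon_\ell(f)^m=1$ for some $m\ge1$. As $\varepsilon_\ell(I_v)$ is
finite, so is $\varepsilon_\ell(D_v)$.

Let $Z$ be the pro-$\ell$ part of the closed subgroup generated by
$\theta(f^m)$. By $(\dag)$, and because stabilizers of elements of
$L^{\ab}$ are open, $w_v$ is $Z$-invariant. Moreover $Z\cong\Z_\ell$,
because $\chi_L(\theta(f^m))=q_v^m$ has infinite order. Thus
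$Z\cap D_\fq=0$ for every place $\fq$ other than $\fp(v)$.

Let $a\in(L^{\ab})^\times$. If $\fp(v)$ exists and is prime to $\ell$,
assume that $a$ is a unit above it. Otherwise let $a$ be arbitrary. We
show that $w_v(a)=0$. Since $w_v\ne0$, this proves all the remaining
assertions.

Replace $Z$ by an open subgroup fixing $a$. Let $E$ and $E_j$ be the
fixed fields of $Z$ and $\ell^jZ$ in $L^{\ab}$. Then $a$ is everywhere a
local norm from $E_j$:
\begin{itemize}
\item[-] Places which do not lie above $\fp(v)$ split completely in
$E_j|E$.
\item[-] If $\fp(v)|\ell$, then $D_{\fp(v)}(\ell)$ has rank at least
$2$ while $Z$ has rank $1$. Hence the local degrees of $E$ above
$\fp(v)$ are divisible by $\ell^\infty$.
\item[-] If $\fp(v)\nmid\ell$, then $Z\cap I_{\fp(v)}=0$. So $E_j|E$ is
unramified above $\fp(v)$, and units are local norms there.
\end{itemize}
By b) we can write $a={\rm N}_{E_j|E}(b)$, and then
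$w_v(a)=\ell^jw_v(b)$. This holds for all $j$, so $w_v(a)=0$. $\Box$

\claim{2} Let $\xi$ be a character of finite order of $A_L$, and let
$S$ be as in c). The classes in $\varphi^*U(L,\xi,S)$ are unramified at
every finite place $v\nmid\ell$, unless $v$ is active and $\fp(v)\in S$.
Furthermore, all but finitely many places of $L$ are of the form
$\fp(v)$ with $v$ active.

\pfclaim{2} By c), a cocycle representing a class in $U(L,\xi,S)$
restricts on $G_{L^{\ab}}$ to a linear combination of Kummer characters
of $S$-units. Apart from the stated exception, Claim~1 shows that its
pull-back vanishes at $s$, and hence on an open subgroup of an
$\ell$-Sylow subgroup of inertia. Restriction to such a subgroup is
injective for $\Qlb$-coefficients. This proves the first assertion.

Now let $S$ consist of the places above $\ell$ and of $e$ further
finite places, none of the form $\fp(v)$ with $v$ active. By c) and d),
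$\varphi^*U(L,1,S)$ has dimension at least $e$, and it consists of
classes unramified outside $\ell$. The character $\chi_L\circ\theta$
ramifies at only finitely many places, since it is the product of a
character of finite order and one with values in a group isomorphic to
$\Z_\ell$. So the classes in $\Hone(G_K,\Qlb(\chi_L\circ\theta))$ which
are unramified outside $\ell$ form a finite-dimensional space
(\cite{NSW}, Ch.~VIII, \S3). Hence $e$ is bounded. $\Box$

\claim{3} Let $v\nmid\ell$ be a finite place such that $B_v$ is
infinite and $\theta(t)\ne0$. Then $\fp(v)$ exists, and
$B_v\subseteq D_{\fp(v)}$.

\pfclaim{3} Let $f'$ be the $\ell$-component of $f$ in the procyclic
group generated by $f$. Then $f'tf'^{-1}=t^u$ with
$u\equiv1\bmod\ell$. With $\sigma:=\theta(f')$ we have
$B_v=\Z_\ell\sigma\oplus\langle\theta(t)\rangle$, and both summands are
nonzero. Let $B_1:=\ell B_v+\langle\theta(t)\rangle$, and let $B_2$ be
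any other subgroup of index $\ell$. Then $\theta(t)\notin B_2$.

Denote the fixed fields of $B_v,B_1,B_2$ by $E,E_1,E_2$. Since $B_v$ is
pro-$\ell$, we have $\mu_\ell\subset E$. So $E_2=E(a^{1/\ell})$ for some
$a\in E^\times$. Consider the homomorphism
$$
\kappa:E_1^\times\to\mu_\ell,\qquad
b\mapsto\varphi(t)(b^{1/\ell})/b^{1/\ell}.
$$
We have $\kappa(a)\ne1$, because $\theta(t)\notin B_2$. On the other
hand, $\varphi(f')(b^{1/\ell})$ is an $\ell$-th root of $\sigma b$, and
the relation between $f'$ and $t$ gives
$\kappa(\sigma b)=\kappa(b)^{1/u}=\kappa(b)$. As $\sigma$ generates
$\Gal(E_1|E)$, it follows that
$\kappa({\rm N}_{E_1|E}\,b)=\kappa(b)^\ell=1$. Thus $a$ is not a norm
from $E_1$.

By b), $a$ fails to be a local norm at some place of $E$, say above the
place $\fq$ of $L$. Such a place splits neither in $E_1$ nor in $E_2$.
Therefore $B_v\cap D_\fq$ is contained neither in $B_1$ nor in $B_2$.
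All elements outside $B_1$ have infinite order, so $\fq=\fp(v)$,
whatever the choice of $B_2$. Hence $B_v\cap D_{\fp(v)}$ lies in no
maximal subgroup of $B_v$, and so it equals $B_v$. $\Box$

\vskip8pt
\noindent
\textbf{Proof of i): } Let $\ell$ be a prime which splits completely in
$L$ and satisfies $\rho_\ell(K)\le\rho_\ell(L)$. Note that
$r_2(K)<\rho_\ell(K)\le\rho_\ell(L)\le n$.

\claim{4} The character $\varepsilon_\ell$ has finite order.

\pfclaim{4} As $\theta$ is open, it induces an injection
$\Hom(A_L,\Q_\ell)\to\Hom(A_K,\Q_\ell)$. By the assumption on $\ell$,
this injection is bijective. So $\log\varepsilon_\ell=x\circ\theta$ for
some $x:A_L\to\Q_\ell$. If $v$ is active, then by Claim~1 the map $x$
vanishes on $B_v$, hence on an infinite subgroup of the rank one module
$D_{\fp(v)}(\ell)$, and hence on $D_{\fp(v)}$. By Claim~2 and
Chebotarev's theorem, $x=0$. $\Box$

\claim{5} If $c\in G_K$ is a complex conjugation, then $\theta(c)$ is
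either $0$ or a complex conjugation at a real place of $L$.

\pfclaim{5} Suppose not, and let $E\subset L^{\ab}$ be the fixed field
of $\theta(c)$. Then $L^{\ab}|E$ is quadratic, $E$ has no real place,
and all its local degrees at finite places are divisible by $2^\infty$.
By b), $-1$ is a norm from $L^{\ab}$. So $L^{\ab}$ is contained in a
cyclic quartic extension $E'|E$, and $E'\subset L^{(2)}$. The element
$\varphi(c)$ is nontrivial on the quadratic subfield of $E'|E$, so it
has order $4$ on $E'$. This contradicts $c^2=1$. $\Box$

\vskip5pt
Put $D_\ell:=\sum_{\fl|\ell}D_\fl$ and
$D_\infty:=\sum_{\fp|\infty}D_\fp$ in $A_L$. Let $X_0$ be the group of
characters of finite order $A_L\to\Qlb^\times$ which are trivial on
$D_\ell+D_\infty$. Let $X_1$ be the set of characters of finite order
which are trivial on $D_\ell$ and nontrivial at every real place. By
a), $X_1$ is nonempty, so it is a coset of $X_0$. In both fields, write
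$S_\ell$ for the set of places above $\ell$.

Let $\xi\in X_1$. Since $L$ has $n$ places above $\ell$, fact c) gives
$$
\dim U(L,\xi,S_\ell)\ge n .
$$
This includes the case $\xi=1$, which can occur only if $r_2(L)\ge1$.

The character $\nu:=\varepsilon_\ell\cdot(\xi\circ\theta)$ has finite
order by Claim~4, and it satisfies $(\chi_L\xi)\circ\theta=\chi_K\nu$.
For active $v$ the place $\fp(v)$ is prime to $\ell$. So Claim~2 and d)
give an injection
$$
\varphi^*:U(L,\xi,S_\ell)\hookrightarrow U(K,\nu,S_\ell).
$$
The character $\chi_L\xi$ is trivial on all complex conjugations. By
Claim~5 the same holds for $\chi_K\nu$, so $\nu$ is nontrivial at every
real place of $K$. Using c) again, we obtain
$$
n\le\dim U(K,\nu,S_\ell)\le
r_2(K)+\#\{\,\lambda|\ell \mid \nu(D_\lambda)=1\,\}.
$$
Since $r_2(K)<n$, the character
$\varepsilon_\ell\cdot(\xi\circ\theta)$ is trivial on $D_\lambda$ for at
least one $\lambda|\ell$.

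For fixed $\lambda$, the set of $\xi\in X_1$ with this property is
either empty or a coset of
$$
Y_\lambda:=\{\,\xi\in X_0\mid\xi(\theta(D_\lambda))=1\,\}.
$$
Thus $X_0$ is covered by at most $d$ cosets of the groups $Y_\lambda$.
By B.~H.~Neumann's lemma \cite{Nm}, if a group is covered by at most $d$
cosets of subgroups, then one of these subgroups has index at most $d$.
The index of $Y_\lambda$ is the order of the image of
$\theta(D_\lambda)$ in $A_L/(D_\ell+D_\infty)$. As $2D_\infty=0$,
assertion i) holds with $N:=2\cdot d!$\,. $\Box$

\vskip8pt
\noindent
\textbf{Proof of ii): } Let $\Omega\subset\overline K$ be a finite
Galois extension of $\Q$ which contains $K$ and all conjugates of $L$,
and let $T$ be the set of the $n$ embeddings $L\hookrightarrow\Omega$.
Each $\tau\in T$ defines a map $\theta_\tau:G_\Omega\to A_L$.

Let $\fP$ be a place of $\Omega$ above a prime $p$ which splits
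completely in $\Omega$. Then $\tau\mapsto\tau^{-1}\fP$ is a bijection
from $T$ onto the set of places of $L$ above $p$. Moreover,
$\theta_\tau$ maps $D_\fP$ onto $D_{\tau^{-1}\fP}$ and $I_\fP$ onto
$I_{\tau^{-1}\fP}$. We deduce that, for all $m\ge2$,
$$
\sum_{\tau\in T}c_\tau\theta_\tau:G_\Omega\to A_L/m
\quad\hbox{has infinite image if }\ 0\ne(c_\tau)\in(\Z/m)^T .
\leqno{\indent(\ddag)}
$$
Indeed, if $p$ is odd and $p\equiv1\bmod m$, then each
$I_{\tau^{-1}\fP}/m$ is cyclic of order $m$. By a), the displayed map is
then nonzero on $I_\fP$. So it ramifies at infinitely many places.

In particular, the maps $\theta_\tau$ are pairwise distinct, which
proves the uniqueness in ii).

\claim{6} After enlarging $\Omega$, there are $c_\tau\in\widehat\Z$
such that $N\theta=\sum_\tau c_\tau\theta_\tau$ on $G_\Omega$.

\pfclaim{6} By i), we have
$N\theta(D_\fP)\subseteq\sum_\tau\theta_\tau(D_\fP)$ for a set of places
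$\fP$ of $\Omega$ of lower density at least $\delta:=1/[\Omega:\Q]$. Let
$\overline A$ be a finite quotient of $A_L$. Almost all places are
unramified for the maps $G_\Omega\to\overline A$ induced by $\theta$ and
the $\theta_\tau$. So by Chebotarev's theorem, the set of
$g\in G_\Omega$ with
$$
N\theta(g)\in\sum_\tau\Z\,\theta_\tau(g)\quad\hbox{in }\overline A
$$
has Haar measure at least $\delta$. Fix $m$, and intersect these sets
over the finite quotients $\overline A$ of $A_L/m$. It follows that the
union of the finitely many closed subgroups
$$
\ker\Big(N\theta-\sum_\tau c_\tau\theta_\tau:G_\Omega\to A_L/m\Big),
\qquad (c_\tau)\in(\Z/m)^T,
$$
has measure at least $\delta$. Those which are not open have measure
zero, and by $(\ddag)$ at most one vector $(c_\tau)$ gives an open
subgroup. Hence exactly one vector does, and the corresponding subgroup
$H_m$ has index at most $1/\delta$.

By uniqueness, these vectors are compatible as $m$ varies, and
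$H_{m'}\subseteq H_m$ for $m|m'$. Since the indices are bounded,
$H:=\bigcap_mH_m$ is open. The required identity holds on $H$, and we
enlarge $\Omega$ so that $G_\Omega\subseteq H$. $\Box$

\claim{7} For every prime $\ell$ there is an embedding
$\tau_\ell:L\hookrightarrow K$ such that
$N\theta^\ell=N\theta_{\tau_\ell}^\ell$ on $G_\Omega$.

\pfclaim{7} Write $c_\tau^\ell\in\Z_\ell$ for the $\ell$-component of
$c_\tau$. These components are not all zero, because $\theta$ is open
and $A_L$ has a quotient $\Z_\ell$. Choose $j$ such that they are not
all divisible by $\ell^j$. Let $v$ be a place of $K$ above a prime
$p\equiv1\bmod\ell^j$ which splits completely in $\Omega$. The elements
$t$ and $f$ at $v$ then lie in $G_\Omega$. By a),
$N\theta(t)=\sum c_\tau^\ell\theta_\tau(t)$ is nonzero, and
$N\theta^\ell(f)=\sum c_\tau^\ell\theta_\tau^\ell(f)$ has infinite
order. So Claim~3 applies, and the last sum lies in a single
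decomposition group. By a) again, exactly one of the $c_\tau^\ell$ is
nonzero. Thus
$$
N\theta^\ell=c\,\theta_\tau^\ell\quad\hbox{on }G_\Omega
$$
for one $\tau\in T$ and some nonzero $c\in\Z_\ell$.

For $g\in G_K$ and $h\in G_\Omega$ we have $\theta(ghg^{-1})=\theta(h)$
and $\theta_\tau(ghg^{-1})=\theta_{g^{-1}\tau}(h)$. Hence
$c\,\theta_\tau^\ell=c\,\theta_{g^{-1}\tau}^\ell$, and $(\ddag)$ with
$m=\ell^j$ gives $g^{-1}\tau=\tau$. So $\tau(L)\subseteq K$.

Finally, applying $\log\chi_L$ to the displayed identity yields
$N\log\varepsilon_\ell=(c-N)\log\chi_K$, first on $G_\Omega$ and then on
$G_K$. An active place exists by Claim~2. At its Frobenius element,
$\log\varepsilon_\ell$ vanishes by Claim~1, whereas $\log\chi_K$ does
not. Therefore $c=N$. $\Box$

\claim{8} One has $\theta^\ell=\theta_{\tau_\ell}^\ell$ on $G_K$.

\pfclaim{8} Put $\tau:=\tau_\ell$ and
$\eta:=\theta^\ell-\theta_\tau^\ell$. By Claim~7, $\eta$ is killed by
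$M:=N[\Omega:K]$. Let $v\nmid\ell$ be a place of $K$ with
$K_v=\Q_p$, where $p$ is the prime below $v$, and let
$\fp:=\tau^{-1}v$. Then $MB_v=MD_\fp(\ell)$, so $B_v$ is infinite and
$\fp(v)=\fp$.

Suppose that $\theta(t)\ne0$. Then $\eta(D_v)\subseteq D_\fp(\ell)$ by
Claim~3. Being torsion, $\eta(D_v)$ lies in $I_\fp$. Now every finite
quotient of $A_L$ kills almost all the groups $I_\fp$. By Chebotarev's
theorem we obtain the following: if $K'|K$ is a finite Galois extension,
and $\theta(t)\ne0$ for almost all $v$ as above which split completely
in $K'$, then $\eta$ vanishes on $G_{K'}$.

We apply this twice, using that the order of $\theta_\tau(t)$ is the
$\ell$-part of $p-1$. First take $K'=K(\mu_{\ell^j})$ with
$\ell^j\nmid M$. For $v$ split in $K'$ we have
$M\theta(t)=M\theta_\tau(t)\ne0$. So $\eta$ vanishes on $G_{K'}$, and in
particular $\eta$ is unramified at all finite places prime to $\ell$.
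Next take $K'=K(\mu_\ell)$. For $v$ split in $K'$ we now have
$\theta(t)=\theta_\tau(t)\ne0$. Thus $\eta$ vanishes on a subgroup of
index prime to $\ell$. As it takes values in a pro-$\ell$ group,
$\eta=0$. $\Box$

\claim{9} The embedding $\tau_\ell$ does not depend on $\ell$.

\pfclaim{9} Suppose that $\tau_\ell\ne\tau_{\ell'}$. By Claim~8,
$\log\varepsilon_\ell=0$, so $\varepsilon_\ell$ has finite order. Let $m$
be a power of $\ell'$ which exceeds this order, and let
$q\equiv1\bmod m$ be an odd prime which splits completely in $\Omega$.
By a), there is a character $\xi:A_L\to\mu_m\subset\Qlb^\times$ which is
surjective on the inertia group of one place above $q$, and is
unramified at the other places above $q$. The inertia groups of
$\Omega$ above $q$ then show that
$$
(\xi\circ\theta_\tau)_{\tau\in T}:G_\Omega\to\mu_m^T
$$
is surjective. By Chebotarev's theorem there is an infinite set $P$ of
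places of $L$, lying above primes $p\ne\ell$ which split completely in
$\Omega$, with the following property: for $\fp\in P$, the character
$\xi$ is trivial on $D_\fp$, and has order $m$ on $D_{\fp'}$ for every
other place $\fp'$ above the same prime.

Let $S$ be the union of $S_\ell$ and a finite subset of $P$, and put
$\nu:=\varepsilon_\ell\cdot(\xi\circ\theta)$. Let $v$ be active for
$\ell$, with $\fp(v)\in S$. By Claim~8 for $\ell$ we have
$\fp(v)=\tau_\ell^{-1}v$. So $\tau_{\ell'}^{-1}v$ is a different place
above the same prime. By Claim~8 for $\ell'$ we have
$\xi\circ\theta=\xi\circ\theta_{\tau_{\ell'}}$. This character has order
$m$ on $D_v$, and hence $\nu(D_v)\ne1$.

There are finitely many such $v$. Let $S'$ consist of them and of the
places of $K$ above $\ell$. By Claim~2 and d), $U(L,\xi,S)$ injects into
$U(K,\nu,S')$. By c), the second space has dimension at most $2d$, since
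only places above $\ell$ and $\infty$ can contribute to it. The
dimension of the first space is unbounded as $S$ grows. This is a
contradiction. $\Box$

\vskip5pt
\noindent
By Claims 8 and 9, $\theta=\theta_\tau$ for a single embedding $\tau$.
This proves ii), and with it Theorem~\ref{main}.

\vskip8pt
\noindent
\textbf{Proof of Corollary \ref{cor}: } In 2) we have
$\rho_\ell(K)=1\le\rho_\ell(L)$ outside a set of density zero, so the
theorem applies.

In 1), condition $(*)$ is trivial, and the embedding
$\tau:K\hookrightarrow K$ is an automorphism. It remains to show that
$\varphi$ is injective. A prolongation of $\tau$ to $K^{(2)}$ defines an
automorphism of $\Gamma_K$ which induces $\theta_\tau$. After composing
$\varphi$ with its inverse, we may assume that $\theta={\rm id}$. Then
$\fp(v)=v$ for all active $v$. By Claim~2 and d), $\varphi^*$ maps each
of the finite-dimensional spaces $U(K,\xi,S)$ injectively, and hence
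bijectively, to itself.

Let $\gamma\in\ker\varphi$. Then $\gamma\in\Gal(K^{(2)}|K^{\ab})$. Every
class in $U(K,\xi,S)$ is a pull-back, so its restriction to this group
vanishes at $\gamma$. As $\xi$ and $S$ vary, the span of these
restrictions contains the $\ell$-adic Kummer character of every element
of $(K^{\ab})^\times$, by c). Hence $\gamma$ fixes all $\ell$-power roots
of elements of $K^{\ab}$, for every $\ell$. These roots generate
$K^{(2)}$, because $K^{\ab}$ contains all roots of unity. So $\gamma=1$.
$\Box$

\end{document}
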